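# Finiteness of Calabi–Yau threefolds with given cubic form and second Chern class

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Calabi–Yau threefold* is a smooth, simply connected, complex projective threefold $X$ with trivial canonical bundle. The lattice $H^2(X,\mathbb Z)=\operatorname{Pic}X$, of rank $\rho$, carries two topological invariants: the cubic form $\alpha^3$ and the linear form $c_2\cdot\alpha$, where $c_2=-p_1/2$.

Wilson conjectured in [W1] that each diffeomorphism class contains only finitely many families of Calabi–Yau threefolds. In [W2] he asked the stronger question whether these two forms alone determine $X$ up to finitely many families. The best previous results known to me are as follows.

* The answer is yes if $\rho\le2$, or if $X$ contains no rigid non-movable surface [W2].
* For $\rho=3$ and a smooth cubic there are partial results, under restrictions on the rigid non-movable surfaces [W3, W4].
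* Calabi–Yau threefolds admitting a fibration form a bounded family [EFGMS, Corollary 1.2]. This builds on work of Gross and of Filipazzi–Hacon–Svaldi.

We answer the stronger question for every Picard number, with no assumption on surfaces or fibrations, outside one explicit degenerate case.

**Theorem 1.** *Let $\Lambda$ be a lattice with a cubic form and a linear form $c_2$. Assume that*

$$(*)\qquad\text{there is no nonzero }G\in\Lambda_{\mathbb R}\text{ with }G^2=0\text{ and }c_2\cdot G=0 .$$

*Then the Calabi–Yau threefolds with these invariants form finitely many deformation families.*

Here $G^2$ denotes the linear form $\alpha\mapsto G\cdot G\cdot\alpha$. Thus $(*)$ says that the cubic hypersurface has no real singular point on the hyperplane $c_2=0$. It holds whenever the cubic has nonzero discriminant, and it fails only in codimension at least two in the space of pairs of forms.

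**Corollary 2.** *Wilson's conjecture holds for every closed simply connected 6-manifold with no nonzero real degree-two class $G$ satisfying $G^2=0=p_1\cdot G$. Under $(*)$, the two forms on $H^2$ bound $b_3(X)$. In particular, the connected sum of such a manifold with sufficiently many copies of $S^3\times S^3$ has no Calabi–Yau structure.*

The proof begins with a result on arbitrary threefolds. The *positive index cone* is the set of classes $\alpha$ such that $\alpha^3>0$ and $\beta\mapsto\alpha\beta^2$ has signature $(1,\rho-1)$.

**Theorem 3.** *Let $X$ be any smooth complex projective threefold. The component $\Omega\subset N^1(X)_{\mathbb R}$ of the positive index cone that contains the ample cone consists of big classes.*

So the cubic form alone supplies a big integral class $D$, up to finitely many choices. We then control the Zariski decomposition of $D$. If its volume is unbounded along a sequence of threefolds, either the threefolds are fibred, or they contain divisors whose classes contradict Schmidt's subspace theorem.

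I do not prove the conjecture when $(*)$ fails. An excluded class $G$ has the numerical properties of the fibre of an abelian surface fibration. The finiteness obtained is not effective.

## 2. Cones on a smooth projective threefold

Products of two divisor classes are regarded as linear forms, and $q_\alpha(\beta,\beta')=\alpha\beta\beta'$. We write $\alpha\le\beta$ if $\beta-\alpha$ is pseudoeffective. Let $M$ be the cone of linear forms that are nonnegative on pseudoeffective classes.

Call a quadratic form $q$ *hyperbolic* if it has exactly one positive eigenvalue; it may be degenerate. We use two elementary facts.

**(L1)** If $q(a,a)\ge0$ and $q(a,\cdot)\ne0$, then $q\le0$ on $a^\perp$. Hence any $b\in a^\perp$ with $q(b,b)\ge0$ satisfies $q(b,\cdot)\in\mathbb R\,q(a,\cdot)$.

**(L2)** For $a,b,c,d$ in the same closed positive cone, $q(a,b)\ge\sqrt{q(a,a)q(b,b)}$ and
$$q(a,c)q(b,d)\le2q(a,b)q(c,d)+2q(b,c)q(a,d).$$

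For the last inequality, normalize $q(d,d)=1$ and $a=d+a'$ with $a'\perp d$, and likewise $b,c$. In the seminorm defined by $-q$ on $d^\perp$,
$$2q(a,c)=|a'-c'|^2+(1-|a'|^2)+(1-|c'|^2).$$
Now apply the triangle inequality.

In this section $X$ is any smooth projective threefold. The convexity in the next lemma is due to Wilson [W2].

**Lemma 2.1.** *The cone $\Omega$ is convex, and $a^2b\ge(a^3)^{2/3}(b^3)^{1/3}$ for $a,b\in\overline\Omega$. For nonzero $a\in\overline\Omega$, the form $q_a$ is hyperbolic and has $\Omega$ in its positive cone.*

*Proof.* The signature condition makes $(\alpha^3)^{1/3}$ locally concave on $\Omega$. This gives the inequality for points on a segment in $\Omega$, and hence on a limit $[a,b]$ of such segments.

Suppose such a limit has $a,b\in\Omega$. Then the cubic is positive on it. If an interior point $c$ had $c\kappa=0$ with $\kappa\ne0$, then $q_a(c,\kappa)=0$ and $q_a(c,c)>0$, so $a\kappa^2<0$. Likewise $b\kappa^2<0$, contradicting $c\kappa^2=0$. Thus $[a,b]\subset\Omega$.

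The pairs joined by a segment therefore form an open and closed subset of $\Omega\times\Omega$, which proves convexity. For the last assertion, $\overline\Omega$ lies in the closed positive cone of the nondegenerate form $q_b$ for each $b\in\Omega$, so $ab^2>0$. ∎

For a prime divisor $E$, the Hodge index theorem on a resolution of $E$ shows that $q_E$ is hyperbolic. Define
$$R=\{\alpha:\ \alpha^2E\ge0,\ \alpha HE\ge0\ \text{ for every prime divisor }E\},\qquad R^\circ=R+\operatorname{Amp}(X),$$
where $H$ is any ample class. The closed convex cone $R$ is independent of $H$ and contains the nef cone. A product of two elements of $R$ lies in $M$.

**Proposition 2.2.** *We have $R^\circ\subset\Omega$, and $\operatorname{vol}(\alpha)\ge\alpha^3$ on $R^\circ$. The map $B\mapsto B^2$ sends $R^\circ$ onto the interior of $M$.*

The volume statement extends [W2, Proposition 4.1]. Its proof uses Mumford's derivation of vanishing from Bogomolov's inequality.

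*Proof.* Let $L$ be a line bundle with class in $R^\circ$, and let $H$ be very ample. Suppose there is a nonsplit extension $0\to\mathcal O\to\mathcal V\to L\to0$. Since $L^2H>0$, Bogomolov's inequality gives a saturated line subsheaf $A\subset\mathcal V$ such that $\xi=2A-L$ has $\xi H^2>0$.

The map $A\to L$ is nonzero and is not an isomorphism. So $\Delta=L-A$ is effective and nonzero. From $c_2(\mathcal V)=0$ we get $\xi^2H\ge L^2H$, and (L2) gives $\xi LH\ge L^2H$. Hence $\Delta LH\le0$, contradicting $L\in R^\circ$.

Thus $H^2(K_X+L)=H^1(-L)^*=0$. Riemann–Roch and continuity give $\operatorname{vol}(\alpha)\ge\alpha^3$ on $R^\circ$.

For $\alpha\in R^\circ$ we have $\alpha^2\in\operatorname{int}M$. If $\alpha$ is also pseudoeffective, then $\alpha^3>0$, so it is big. By connectedness, every $\alpha\in R^\circ$ is big and has $\alpha^3>0$.

If $\alpha\kappa=0$ with $\kappa\ne0$, then $E\kappa^2\le0$ for all prime $E$ by (L1), and $H\kappa^2<0$. Writing $\alpha$ as a positive multiple of $H$ plus an effective class gives $\alpha\kappa^2<0$, a contradiction. So $q_\alpha$ is nondegenerate, and $R^\circ\subset\Omega$.

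In particular, squaring is an open map $R^\circ\to\operatorname{int}M$. To see that its image is closed, suppose $B_k^2\to\gamma\in\operatorname{int}M$. Lemma 2.1 bounds $B_k^3$ in terms of $B_k^2H$. Also $B_k^3=B_k^2\cdot B_k\ge c|B_k|$ for some $c>0$. So a subsequence converges to some $B\in R$ with $B^2=\gamma$.

For all small $t\ge0$ we have $(B-tH)^2\in\operatorname{int}M$. Hence $B-tH$ stays in the positive cone of every $q_E$, and $B\in R^\circ$. ∎

*Proof of Theorem 3.* If $D\in\Omega$, then $B^2D>0$ for all $B\in R^\circ$ by Lemma 2.1. By Proposition 2.2, $D$ is nonnegative on $M$, so it is pseudoeffective. Since $\Omega$ is open, $D$ is big. ∎

**Lemma 2.3.** *If $B\in R^\circ$ and $\beta$ lies in the closed positive cone of $q_B$, then*
$$\operatorname{vol}(\beta)\le48\,(B^2\beta)^3/(B^3)^2 .$$

*Proof.* Let $\pi$ be a smooth modification of $X$, and let $A\le\pi^*\beta$ be nef and big. We omit pullbacks. Since $BH\in M$, we have $0\le ABH\le\beta BH$. The Hodge index theorem and (L2) for $q_B$ give
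$$A^2H\le\frac{(\beta BH)^2}{B^2H}\le16\Big(\frac{B^2\beta}{B^3}\Big)^2B^2H.\tag{1}$$
By Siu's inequality [Laz, 2.2.15], $\beta-tH$ is pseudoeffective for $t=A^3/(3A^2H)$. Hence $B^2\beta\ge tB^2H$. This gives the stated bound for $A^3$, and Fujita approximation finishes the proof. ∎

**Lemma 2.4.** *For $D\in\Omega$ there is $B_0\in R^\circ$ with $B_0\le D$ such that $B_0^3$, $B_0^2D$ and $\operatorname{vol}(D)$ agree up to absolute constant factors.*

*Proof.* Let $w>0$ be the infimum of $B^2D/(B^3)^{2/3}$ on $R^\circ$. Choose $B\in R^\circ$ with $B^3=1$ and $B^2D\le2w$.

Given $\delta\in M$ with $\delta(D)=w$, write $B^2+\delta=B_1^2$ with $B_1\in R^\circ$. Then $(B_1^3)^{2/3}\le3$, so $B^2B_1\le B_1^3\le6$. By (L2), $\delta(B)\le BB_1^2\le36$.

Therefore $B_0=wB/36$ satisfies $B_0\le D$ and $B_0^3\le B_0^2D\le72B_0^3$. Proposition 2.2 gives $B_0^3\le\operatorname{vol}(D)$, and Lemma 2.3 gives the reverse bound. ∎

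## 3. Divisors on Calabi–Yau threefolds

From now on $X$ is a Calabi–Yau threefold. Since we are counting deformation families, we may assume that $X$ is general in moduli. "Movable" means lying in the closed movable cone. We use the following known results.

**(F1) Zariski decomposition** ([N, Chapter III], [FKL], [BFJ]). A big class decomposes as $\alpha=P(\alpha)+N(\alpha)$. The class $P(\alpha)$ is movable, has the same volume as $\alpha$, and is monotone in $\alpha$. The effective divisor $N(\alpha)$ has at most $\rho$ components, and its coefficients are subadditive in $\alpha$. Adding an effective divisor supported on $N(\alpha)$ does not change $P(\alpha)$.

For effective $\Delta$, we have $\operatorname{vol}(\alpha-\Delta)=\operatorname{vol}(\alpha)$ if and only if $N(\alpha)-\Delta$ is effective. The volume is $C^1$ on the big cone. At a nef class $\alpha$ its derivative is $3\alpha^2$. In general its derivative in an ample direction $H$ is $3\sup A^2H$, taken over nef $A\le\pi^*\alpha$ on modifications.

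**(F2) Chambers** ([K], [Ko], [BCHM]). Inside the big cone, the movable cone is a locally finite union of the nef cones of the smooth flopped models of $X$. These are locally rational polyhedral there, and their facets correspond to extremal contractions. The map $P$ is locally piecewise linear. The exceptional divisor $E$ of a divisorial extremal contraction is a conic bundle or a generalized del Pezzo surface [W1]. It is covered by contracted curves $l$ with $-3\le E\cdot l\le-1$.

**(F3) Flop formula** ([W2, (1)]). A big movable class $A$ becomes nef on a smooth model $X'$ after $A$-negative flops. Denote intersection numbers on $X'$ by primes. There are finitely many linear forms $\varphi$, possibly repeated, with $\varphi(A)>0$ and
$$(\beta^3)'=\beta^3+\sum\varphi(\beta)^3,\qquad c_2(X')\cdot\beta=c_2\cdot\beta-2\sum\varphi(\beta).$$
Each flop contributes at least one form. Miyaoka's inequality on $X'$ gives $c_2\cdot A\ge2\sum\varphi(A)\ge0$.

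**(F4) Prime divisors** ([W2, §2]). After $E$-negative flops, a prime divisor $E$ becomes either nef, or exceptional with $c_2(X')\cdot E\ge-6$ and $2(E^3)'+c_2(X')\cdot E=12$. The flop formula therefore gives, on $X$,
$$c_2\cdot E\ge-6,\qquad E^3\ge-(c_2\cdot E+7)^3 .$$

**(F5) Boundedness criteria.** Calabi–Yau threefolds with a big movable integral class $A$ for which $|A^3|$ and $c_2\cdot A$ are bounded form finitely many families [W2, Proposition 1.1]. So do fibred Calabi–Yau threefolds [EFGMS]. A nef rational class $A$ with $c_2\cdot A>0$ is semiample ([O]; see also [LOP, §2.1]).

We need three further lemmas.

**Lemma 3.1.** *Put $m=(3^\rho)!$. If $\alpha$ is big and integral, then $mP(\alpha)$ is integral. In particular $\operatorname{vol}(\alpha)\in m^{-3}\mathbb Z$.*

*Proof.* Write $\alpha=P+\sum a_jE_j$. For $t>0$, the class $P+tE_j$ is not movable. So some facet of the movable cone through $P$ has inner normal negative on $E_j$.

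This facet comes from a divisorial contraction on a flopped model, and its normal is a covering curve $l_j$ as in (F2). Such a curve is nonnegative on every prime divisor except the contracted one, which must therefore be $E_j$.

The integer matrix $J=(-l_j\cdot E_k)$ has nonpositive off-diagonal entries and diagonal entries in $\{1,2,3\}$. Write $P=H+\sum b_kE_k+\Delta$, where $H$ is ample, $b_k\ge0$, and $\Delta$ is effective and contains no $E_k$. Since $l_j\cdot P=0$, every entry of $Jb$ is positive.

Thus $J$ is a nonsingular M-matrix, and Gaussian elimination gives $0<\det J\le\prod J_{jj}\le3^\rho$. As $Ja=(-l_j\cdot\alpha)_j$ is integral, so is $ma$. ∎

**Lemma 3.2.** *If $B\in R$ and $B^3=0$, then $B$ is nef.*

*Proof.* For ample $H$ and $t>0$, put $h(t)=\operatorname{vol}(B+tH)-(B+tH)^3\ge0$. Apply the first inequality in (1) with both classes equal to $B+tH$. With (F1), it gives $h'\le0$. Lemma 2.3 gives $h(t)\to0$ as $t\to0$. Hence $h\equiv0$.

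Suppose $B$ is not nef. For general $H$, the path $B+tH$ leaves the nef cone through the interior of a facet as $t$ decreases. The curves contracted by this facet have negative $B$-degree. A curve moving in a prime divisor has nonnegative $B$-degree, because $B\in R$. So the contraction is small. Just beyond the facet, (F3) gives $h>0$, a contradiction. ∎

**Lemma 3.3.** *For every prime divisor $E$ and nef class $H$, we have $2E^2H\ge-3c_2\cdot H$.*

*Proof.* We may assume that $H$ is ample and $E^2H<0$. Let $\mathcal K=\ker(T_X\to\mathcal O_E(E))$. This map is surjective outside codimension two, so
$$c_1(\mathcal K)=-E,\qquad\operatorname{ch}_2(\mathcal K)=-c_2-\tfrac12E^2+Z,$$
with $Z$ an effective 1-cycle. The discriminant $c_1^2-6\operatorname{ch}_2$ of $\mathcal K$ is $4E^2+6c_2-6Z$.

If the lemma fails, the discriminant has negative $H$-degree. Bogomolov's instability theorem (see [Lan, Theorem 3.4], with no error term in characteristic zero) gives a subsheaf $\mathcal A\subset\mathcal K$ such that
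$$\xi=c_1(\mathcal A)/\operatorname{rk}\mathcal A+E/3$$
lies in the open positive cone of $q_H$. Since $\mathcal A\subset T_X$, the class $-c_1(\mathcal A)$ is pseudoeffective [CP]. Thus $\xi\le E/3$.

Choose $t>0$ so that $B=H+tE$ satisfies $BHE=0$. Then $BH\in M$, so $BH\xi\le0$. But $B$ and $\xi$ both lie in the open positive cone of $q_H$, a contradiction. ∎

## 4. The key estimate

Fix data satisfying $(*)$, a component $\Omega$ of the positive index cone, an integral class $D\in\Omega$, and a Euclidean norm defined over $\mathbb Q$. The constants in $\lesssim$ and $\asymp$ depend only on these choices. By compactness, $(*)$ gives
$$|\alpha|^2\lesssim|\alpha^2|+(c_2\cdot\alpha)^2.\tag{2}$$

Let $X$ realize these data, with ample cone in $\Omega$. Put
$$V=\operatorname{vol}(D),\qquad K=\{\beta:-D\le\beta\le D\}.$$
Let $\varepsilon$ be the least number with $\Lambda_{\mathbb R}=\Lambda+\varepsilon K$, and put $S=(\varepsilon V)^{1/2}$. By Theorem 3, the compact body $K$ contains a fixed ball, so $\varepsilon\lesssim1$. By Lemma 3.1, $V\gtrsim1$.

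**Proposition 4.1.** *We have $S\gtrsim1$. If $B\in R$, $B\le D$ and $\alpha=D\pm B/2$, then every coefficient of $N(\alpha)$ is $\lesssim S$.*

*Proof.* Note that $D/2\le\alpha\le3D/2$. Choose $\alpha'\in\Lambda$ in $4\varepsilon\alpha+\varepsilon K$. Then $2\varepsilon\alpha\le\alpha'\le6\varepsilon\alpha$. Lemma 3.1 applied to $\alpha'$ gives
$$\varepsilon^3V\gtrsim1,\tag{3}$$
and hence $S\gtrsim1$.

Write $\alpha=P+N$, and assume $N\ne0$. Let $Z$ be the reduced support of $N$, and let $E$ be a component with the largest coefficient $\sigma$. Let $\sigma_0$ be the largest coefficient of $N(D)$, or zero if $N(D)=0$.

*Step 1: a polarization that detects $E$.* The numbers $\operatorname{vol}(\alpha'+kZ)$, for $k\in\mathbb N$, are nondecreasing, bounded, and in $m^{-3}\mathbb Z$. So they are eventually constant. For large $k$ put $A_0=P(\alpha'+kZ)$. By (F1),
$$2\varepsilon P\le A_0\le6\varepsilon P,$$
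and $N(A_0+Z')=Z'$ for every effective $Z'$ supported on $Z$.

Set $\beta_s=A_0+(Z-E)-sE$ and $g(s)=\operatorname{vol}(\beta_s)$. The function $g$ is constant for $s\le0$, and $g(1)<g(0)$. Since $mA_0$ is integral, Lemma 3.1 gives $g(0)-g(1)\ge m^{-6}$.

Let $0<\eta\le m^{-6}/2$, to be chosen later. All constants below are independent of $\eta$. There is a first $s_1\in(0,1)$ with $g'(s_1)=-\eta$, and $g\ge g(0)/2$ on $[0,s_1]$. Hence we can choose a general $s\in(0,s_1)$ with
$$-\eta\le g'(s)\le0,\qquad g''(s)\le-\eta .$$

Put $A=P(\beta_s)/\varepsilon$, so that $A\le6P$. Take $X'$ and the forms $\varphi$ from (F3). Since $s$ is general, $P(\beta_s)$ varies affinely and stays nef on $X'$ under small changes of $s$.

Let $E_k$ be the components of $N(\beta_s)$. By subadditivity they include all components of $Z-E$. The class $E^*=-\frac d{ds}P(\beta_s)$ is $E$ plus a combination of the $E_k$. By (F1), $(A^2E_k)'=0$, and differentiating in $s$ gives $(AE^*E_k)'=0$. Our choice of $s$ gives
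$$(A^3)'\asymp V,\qquad0\le(A^2E)'\le\eta\varepsilon^{-2},\qquad(AE^{*2})'\le-\eta/(6\varepsilon).$$

Using (3),
$$(A^2P)'\lesssim(A^2A_0)'/\varepsilon\le(A^3)'+\eta\varepsilon^{-3}\lesssim V.$$
Therefore $w=(A^2D)'\le2(A^2\alpha)'\lesssim V+\sigma\eta\varepsilon^{-2}$. Put $W=V+w^2/V$. Then $w\le W$, and (3) gives
$$W\lesssim V+\sigma^2\eta^2/\varepsilon.\tag{4}$$

*Step 2: the Hodge seminorm.* By the Hodge index theorem on $X'$,
$$\|\beta\|^2=\frac{((A^2\beta)')^2}{(A^3)'}-(A\beta^2)'$$
is positive semidefinite. So is $Q(\beta)=\sum\varphi(A)\varphi(\beta)^2$. The flop formula gives
$$\|\beta\|^2+Q(\beta)=\frac{((A^2\beta)')^2}{(A^3)'}-A\beta^2.\tag{5}$$
Since $K$ contains a fixed ball, it follows that
$$\|\beta\|^2+Q(\beta)\lesssim W+|A|\qquad\text{for }|\beta|\lesssim1.\tag{6}$$

Since $AB^2\ge0$ and $0\le B\le D$, (5) also gives $\|B\|^2\lesssim W$. Since $P$ is movable, $(AP^2)'\ge0$, so $\|P\|^2\lesssim V$.

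The class $N-\sigma E^*$ is a combination of the $E_k$, which are orthogonal to $E^*$ for this seminorm. As $N=D\pm B/2-P$, we obtain
$$\sigma^2\eta/(6\varepsilon)\le\sigma^2\|E^*\|^2\le\|N\|^2\lesssim W+|A|.\tag{7}$$

*Step 3: bounding $|A|$.* Let $P_0=P(D)$, so that $A\le9P_0$. For any prime divisor $E'$, the numbers $\operatorname{vol}(P_0-kE')\in m^{-6}\mathbb Z$ decrease strictly while they are positive. So $tE'\le P_0$ implies $t\lesssim V$.

In particular the coefficients of $N(10P_0-A)$ are $\lesssim V$. By (F3) and (F4), $c_2\cdot(10P_0-A)\ge-O(V)$. Also $c_2\cdot P_0\lesssim1+\sigma_0$. Hence
$$0\le2\sum\varphi(A)\le c_2\cdot A\lesssim L:=W+\sigma_0 .$$
For $|\beta|\le1$, Cauchy–Schwarz and (6) give
$$|A^2\beta|\le|(A^2\beta)'|+\Big(\sum\varphi(A)^3\Big)^{1/2}Q(\beta)^{1/2}\lesssim L+L^{3/2}(L+|A|)^{1/2}.$$
By (2), $|A|^2\lesssim L^2+L^{3/2}|A|^{1/2}$. Thus $|A|\lesssim L$.

Combining this with (4) and (7) gives
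$$\sigma^2\eta/\varepsilon\lesssim V+\sigma_0+\sigma^2\eta^2/\varepsilon .$$
For a sufficiently small fixed $\eta$, we get $\sigma^2\lesssim\varepsilon(V+\sigma_0)$. The case $B=0$ gives $\sigma_0\lesssim S\lesssim V$, and the general case follows. ∎

By (F3) and (F4), the proposition gives $c_2\cdot(D\pm B/2)\ge-O(S)$. Applying these facts again to the individual summands gives the following.

**Corollary 4.2.** *For $B$ and $\alpha$ as above, $|c_2\cdot B|\lesssim S$. Every summand $n=aE$ of $N(\alpha)$ satisfies*
$$a\lesssim S,\qquad|c_2\cdot n|\lesssim S,\qquad n^3\ge-O(S^3).$$

## 5. An infinite sequence

Suppose Theorem 1 fails. Take pairwise non-deformation-equivalent threefolds $X_i$, general in moduli, that realize the data. The positive index cone is semialgebraic, so we may assume that their ample cones lie in one component $\Omega$. Fix $D$ as in §4.

We usually suppress the index $i$ and pass to subsequences freely. From now on, constants may depend on the sequence but not on $i$.

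If $V$ is bounded, Proposition 4.1 and (F4) bound $c_2\cdot P(D)$. Then (F3) bounds $|P(D)^3|$. The integral class $mP(D)$ contradicts (F5). So we may assume that $V\to\infty$.

Take $B_0$ from Lemma 2.4, and put $\lambda=|B_0|$ and $\widehat B=B_0/\lambda$. Since $B_0^2$ is nonnegative on $\Omega$, we have $|B_0^2|\asymp B_0^2D\asymp V$. Corollary 4.2 and (2) now give
$$\lambda\asymp V^{1/2},\qquad S\asymp\lambda\varepsilon^{1/2}.$$
Let $\widehat B\to G\in\overline\Omega$, and put
$$z=G^2,\qquad T=\ker z.$$
Then $z(D)>0$ and $G^3=0$. In particular $G\in T$, and $G$ lies in the open positive cone of $q_D$.

**Lemma 5.1.** *Every limit of unit vectors $B\in R(X_i)$ lies in $\overline\Omega\cap T$. Uniformly for these vectors, $|c_2\cdot B|\lesssim\varepsilon^{1/2}$.*

*Proof.* For $B\in R$ we have $B^2D\ge B^2B_0\ge(B^3)^{2/3}(B_0^3)^{1/3}$. So $B^3\lesssim1/\lambda$ if $|B|\le3$. Mixed products on $R$ are nonnegative, so every product of three unit vectors of $R$ is $\lesssim1/\lambda$. In particular $\widehat B^2B\to0$, which proves the first claim.

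For unit vectors $B\in R$ and $B'\in R^\circ$, (L2) for $q_{B'}$ gives
$$(B'^2B)(B'\widehat BD)\le2(B'^2\widehat B)(B'BD)+2(B'\widehat BB)(B'^2D)\lesssim B'^2D/\lambda .$$
Also $B'\widehat BD\gtrsim1$, since $\widehat B\to G$. By Proposition 2.2, $c\lambda B\le D$ for a fixed $c>0$. Apply Corollary 4.2 to $c\lambda B$. ∎

**Lemma 5.2.** *(a) If $0\ne B\in\overline\Omega\cap T$, then $GB\in\mathbb R_{>0}z$ and $B^2\in\mathbb Rz$.*

*(b) Let $B_k\in\Omega$ with $B_k/|B_k|\to B$, and suppose that positive multiples of $B_k^2$ converge to $\gamma$. If some $G'\in T$ satisfies $BG'\in\mathbb R_{>0}z$ and $\gamma(G')=0$, then $\gamma\in\mathbb Rz$.*

*Proof.* (a) By (L1) for $q_G$, we have $GB=cz$. Here $c>0$, because $q_D(G,B)>0$. Now apply (L1) to $q_B$ and its isotropic vector $G$.

(b) Fix $y\in T$. For a large constant $C$ and small $s\ne0$, the vector $G'+sy+Cs^2D$ lies in the open positive cone of $q_B$. It therefore lies in that of $q_{B_k}$ for large $k$. Hence $s\gamma(y)+Cs^2\gamma(D)\ge0$, which forces $\gamma(y)=0$. ∎

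We may assume either that $\varepsilon\gtrsim1$ or that $\varepsilon\to0$. We treat the two cases in turn.

## 6. The case $\varepsilon\gtrsim1$: fibrations

*Step 1: $T$ is rational, and $z$ is uniformly bounded on $K$.* Let $\gamma_i\in M(X_i)$ with $\gamma_i(D)=1$. These forms are bounded, being nonnegative on $\Omega$. Since $0\le\gamma_i(B_0)\le1$, every limit vanishes on $G$. Proposition 2.2 and Lemmas 5.1 and 5.2 give
$$\gamma_i\to z/z(D).\tag{8}$$
Hence any fixed bounded subset of $\{|z|\le\kappa z(D)/2\}$, where $\kappa>0$, lies in $\kappa K$ for large $i$.

If $T$ is irrational, then $z(\Lambda)$ is dense in $\mathbb R$. For every $\kappa$, the lattice translates of some such bounded subset then cover $\Lambda_{\mathbb R}$. This forces $\varepsilon\to0$, so $T$ is rational.

If $\sup_K|z|\to\infty$, there is $\beta_i\in o(1)K$ such that $z(\beta_i)$ generates $z(\Lambda)$. The lattice translates of $[0,1]\beta_i$ plus a fixed bounded subset of $T$ cover $\Lambda_{\mathbb R}$. Again $\varepsilon\to0$. So $z$ is uniformly bounded on $K$.

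*Step 2: a rational subspace containing $\overline\Omega\cap T$.* Let
$$\Sigma=\{v\in T_{\mathbb C}:v^2\in\mathbb Cz\},\qquad Y=\{y\in\Lambda_{\mathbb R}\cap\operatorname{span}\Sigma:\ y\Sigma\subset\mathbb Cz\}.$$
By Step 1, the subspace $Y$ is defined over $\mathbb Q$.

Take $G'\in\overline\Omega\cap T$ with $G'^2\ne0$, and take $a+\sqrt{-1}\,b\in\Sigma$ with $a,b$ real. Then $ab$ and $a^2-b^2$ are multiples of $z$.

Fix $s>0$. For large $i$, the class $D-sG'$ is big by (8). By Carathéodory's theorem it is a sum of at most $\rho$ positive multiples $n$ of prime divisors. Each $n$ lies in $K$, so $z(n)=O(1)$ independently of $s$.

The Gram matrix of $q_n$ on $a,b$ is therefore $(b^2n)I+O(1)$. It cannot be positive definite, so $b^2n\le O(1)$. Summing gives $b^2D-s\,b^2G'\le O(1)$ for every $s$. Thus $b^2G'\ge0$, and (L1) gives $G'b\in\mathbb Rz$. The same argument applies to $a$.

Hence $G'\in Y$. Taking $G'=G$ and $G'=G+B$, with $B\in\overline\Omega\cap T$, shows that $\overline\Omega\cap T\subset Y$.

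On $Y$ we have $ab=\langle a,b\rangle z$, where $\langle\ ,\ \rangle=q_D/z(D)$ is nondegenerate and hyperbolic. Let $\mathcal C$ be its open positive cone containing $G$. For $B\in\Omega$, the form $q_B|_Y$ equals $z(B)\langle\ ,\ \rangle$, so $\mathcal C$ lies in the positive cone of $q_B$. By Proposition 2.2, the classes in $\mathcal C$ are pseudoeffective.

*Step 3: a nef class in $Y$.* Fix an integral class $G_1\in\mathcal C$. For a large constant $C$ we have $CG-G_1\in\mathcal C$. Using (L2) for $q_G$, and then Step 1,
$$B_0^2G_1\lesssim B_0^2G\lesssim z(B_0)\lambda\lesssim\lambda .$$
Lemma 2.3 gives $\operatorname{vol}(G_1)\lesssim\lambda^3/V^2\to0$. By Lemma 3.1, $G_1$ is not big for large $i$.

Fix such an $i$, and choose $0\ne\gamma\in M$ with $\gamma(G_1)=0$. Write $\gamma=\lim B_k^2$ with $B_k\in R^\circ$ and $B_k/|B_k|\to B\in R$.

If $z(B)>0$, a neighbourhood of $G_1$ lies in the positive cone of $q_{B_k}$ for large $k$. Then $\gamma\ge0$ near $G_1$, which is impossible. So $B\in\overline\Omega\cap T\subset Y$.

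Lemma 5.2(b), with $G'=G_1$, gives $z\in M$. Since $B^3=0$, Lemma 3.2 shows that $B$ is nef.

*Step 4: $c_2\cdot B>0$ for large $i$.* Suppose $c_2\cdot B=0$. By Lemma 3.3, every prime divisor lies in the closed positive cone of $q_B$. Hence $BD\in M$. But $BDG\gtrsim1$ and $BD^2\lesssim1$, contradicting (8) for large $i$.

*Step 5: making $B$ rational.* If the ray of $B$ is irrational, let $Y_1\subset Y$ be the smallest rational subspace containing $B$. It meets $\mathcal C$, since otherwise $\mathbb RB$ would be its radical and hence rational. Choose a basis $a_j$ of $Y_1$ inside $\mathcal C$, and an integral ample class $H$.

Only finitely many prime divisors $E$ have $a_jHE<0$ for some $j$. Indeed, such an $E$ is a component of $N(a_j+tH)$ for all small $t>0$, and that divisor has at most $\rho$ components.

For each of these $E$, the rational form $HE$ is nonzero on $Y_1$. By minimality of $Y_1$, we have $BHE>0$. So for all small $t_j>0$, the class $B'=B+\sum t_ja_j$ has $B'HE\ge0$ for every prime $E$. Also $B'^2\in\mathbb R_{>0}z\subset M$. Thus $B'\in R$, and it is nef by Lemma 3.2. We can choose $B'$ rational with $c_2\cdot B'>0$.

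In either case $X_i$ has a rational nef class with cube zero and positive $c_2$. By (F5), this class defines a fibration, so the $X_i$ lie in finitely many families. This is a contradiction.

## 7. The case $\varepsilon\to0$: Diophantine approximation

Now $S=o(\lambda)$, and Lemma 5.1 gives $c_2\cdot G=0$. We first note that
$$e\in T,\quad e^2\in\mathbb Rz,\quad c_2\cdot e=0\quad\Longrightarrow\quad e\in\mathbb RG.\tag{9}$$
Indeed, (L1) gives $Ge\in\mathbb Rz$, so all products in $\operatorname{span}(G,e)$ are multiples of $z$. If this span were a plane, a nonzero $q_D$-isotropic vector in it would violate $(*)$.

By (9) and Lemmas 5.1 and 5.2(a), the unit vectors of $R(X_i)$ converge uniformly to $G$.

### 7.1. A prime divisor in the direction $-G$

Let $\alpha=D-B_0/2$, and let $H$ be a unit ample class. Then $HD\alpha/\lambda\to-z(D)/2$. On the other hand $HD\,P(\alpha)\ge0$, since $D$ and $P(\alpha)$ lie in the closed positive cone of $q_H$.

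So some summand $n=aE$ of $N(\alpha)$ has $-HDn\gtrsim\lambda$. In particular $|n|\gtrsim\lambda$, and $|E|\to\infty$ because $a\lesssim S$.

Let $n/|n|\to e$. Corollary 4.2 gives $c_2\cdot e=0$ and $e^3\ge0$. Since $0\le H^2n\le H^2D$, we also have $e\in T$.

Put $n'=n-hD$, where $h=H^2n/H^2D\in[0,1]$. Then $H^2n'=0$, and Lemma 3.3 gives
$$-Hn'^2\le-Hn^2\lesssim a^2 .$$
Cauchy–Schwarz for $-q_H$ on $\ker H^2$ now gives $|Hny|\lesssim a+1=o(\lambda)$ for unit $y\in\ker H^2$. Since $|HnD|\gtrsim\lambda$, the hyperplanes $\ker(Hn)$ converge to $T$.

By (L1), $q_E\le0$ on $\ker(Hn)$. Hence $q_e\le0$ on $T$. Together with $e^3\ge0$, this gives $e^2\in\mathbb Rz$. By (9) and the sign of $HDn$, we conclude that $e=-G$.

It follows that $q_G$ is both nonnegative and nonpositive on $T$, so it vanishes there. We can therefore write
$$q_G(\beta,\beta')=x(\beta)z(\beta')+z(\beta)x(\beta'),\qquad x(G)=1,$$
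for a linear form $x$. Put $U=T\cap\ker x$, and choose $D_0\in\ker x$ with $z(D_0)=1$. Every class has the form $\beta=xG+zD_0+u$ with $u\in U$, and
$$\beta^3=3x^2z+(zD_0+u)^3 .$$

For $u\in U$ and $\theta\ge0$ we have
$$q_u|_U\le\theta|\cdot|^2,\quad u^3\ge-\theta^3,\quad|c_2\cdot u|\le\theta\quad\Longrightarrow\quad|u|\lesssim\theta.\tag{10}$$
Otherwise compactness gives a unit $u\in U$ satisfying the hypotheses with $\theta=0$. Then $u^2$ vanishes on $U$ and on $G$, contradicting (9).

The class $G$ is algebraic. To see this, consider the real points $[G']$ with $G'^3=c_2\cdot G'=0$ and $\operatorname{rank}q_{G'}=2$. They form a semialgebraic set defined over $\mathbb Q$. A limiting secant direction at $G$, in the chart $x=1$, would be a nonzero $u\in U$ with $c_2\cdot u=0$ and $q_u|_U=0$. This is excluded by (10), so $[G]$ is an isolated point.

We may therefore take $D_0$ and all the coordinates above to be algebraic.

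### 7.2. Estimates

Write $E=-tG+\zeta D_0+u$, where $t\to\infty$ and $|\zeta|+|u|=o(t)$. Since $at\gtrsim\lambda$ and $a\lesssim S$, we have $1\lesssim S/a\lesssim t\varepsilon^{1/2}$. Put
$$\theta=\max(1,t\varepsilon^{1/2})\asymp t\varepsilon^{1/2}.$$
Then $1\le\theta\le t$ for large $i$.

We have $q_E(G,G)=\zeta$, $q_E(G,D_0)=-t$ and $q_E(G,U)=0$. On $\ker x$, the form $q_E$ has norm $o(t)$. In particular $q_E$ is positive on $D_0-G$.

For unit $u'\in U$, some $u'+sG$ with $s=o(1)$ is $q_E$-orthogonal to $D_0-G$. By (L1),
$$q_E(u',u')\le o(|\zeta|).\tag{11}$$

Normalize $B\in R^\circ$ as $B=G+z_BD_0+u_B$. Then $z_B>0$, and $z_B,u_B\to0$ uniformly. By (11),
$$0\le B^2E\le\zeta+o(|\zeta|)-(2-o(1))\,tz_B .$$
So $\zeta>0$ and $tz_B\le\frac23\zeta$.

Since $q_B(G,G)=z_B>0$ and $q_B(G,U)=0$, the form $q_B$ is nonpositive on $U$. For a normalized ample class $H$, this gives
$$HE^2\le t^2z_H-2t\zeta+o(t\zeta)\le-t\zeta .$$
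Lemmas 3.3 and 5.1 give $t\zeta\lesssim c_2\cdot H\lesssim\theta/t$. Therefore
$$0<\zeta\lesssim\theta/t^2,\qquad z_B\lesssim\theta/t^3.\tag{12}$$

By Corollary 4.2, $|c_2\cdot E|\lesssim\theta$ and $E^3\ge-O(\theta^3)$. Also $E^3=u^3+O(t^2\zeta)$. Now (10), (11) and (12) give
$$|u|\lesssim\theta.\tag{13}$$

Similarly, $q_B|_U\le0$ and $B^3>0$ give $q_{u_B}|_U\le O(z_B)$ and $u_B^3\ge-O(z_B)$. Lemma 5.1 gives $|c_2\cdot u_B|\lesssim\theta/t$. Thus $|u_B|\lesssim\theta/t$ by (10).

We also have $|q_B(u_B,u_B)|\lesssim z_B$. For unit $u'\in U$, Cauchy–Schwarz for $-q_B|_U$ gives
$$|B^2u'|\lesssim(z_B\theta/t)^{1/2}+z_B\lesssim\theta/t^2 .$$
Finally, $B^2G=2z_B\lesssim\theta/t^3$, $|B^2D_0|\lesssim1$ and $B^2D\asymp1$.

For $1\le\kappa\le t$, define the norm
$$|xG+zD_0+u|_\kappa=\max\big(|x|/t,\ |u|,\ t^2|z|/\kappa\big).$$
Our estimates say that $|B^2\beta|\lesssim\theta t^{-2}|\beta|_\theta\,B^2D$ for all $B\in R^\circ$. By Proposition 2.2, and by (12) and (13),
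$$\{|\beta|_\theta\le1\}\subset O(\theta t^{-2})\,K,\qquad|E|_1\lesssim\theta,\qquad E\notin T.\tag{14}$$

### 7.3. The contradiction

We use Schmidt's subspace theorem [S]. It says that for independent linear forms $L_1,\dots,L_k$ in $k\ge2$ variables with algebraic coefficients, and $\delta>0$, the nonzero integer solutions of $\prod|L_j(\beta)|\le|\beta|^{-\delta}$ lie in finitely many proper rational subspaces.

Let $\Lambda_0=\Lambda\cap T$, and let $r\ge1$ be the rank of $\overline\Lambda=\Lambda/\Lambda_0$. Put $d=2$ if $G\in\Lambda_0\otimes\mathbb R$, and $d=1$ otherwise.

**Lemma 7.1.** *Let $\eta>0$. For large $t$ and all $\kappa\in[1,t]$:*

1. *every $\beta\in\Lambda\setminus\Lambda_0$ has $|\beta|_\kappa\ge(t^d/\kappa)^{1/r}t^{-\eta}$;*
2. *the covering radius of $\Lambda$ for $|\cdot|_\kappa$ is $\lesssim(t^d/\kappa)^{1/r}t^{\eta}$.*

*Proof.* The image of the unit ball in $\overline\Lambda_{\mathbb R}$ is comparable to a box $|L_j|\le b_j$, for fixed independent algebraic forms $L_1,\dots,L_r$. Here $L_1=z$ and $b_1=\kappa t^{-2}$. If $d=1$, one further $b_j$ equals $t$. All the other $b_j$ equal $1$. Their product is $v=\kappa t^{-d}\le1$.

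Suppose that, along a sequence $t\to\infty$, there are nonzero $\beta\in\overline\Lambda$ of quotient norm less than $v^{-1/r}t^{-\eta}$. Choose a rational subspace of least dimension $k$ containing infinitely many terms of this sequence.

The form $z$ is injective on $\overline\Lambda$, so it is nonzero on this subspace. Choose $k$ of the forms $L_j$, including $z$, that are independent on it. The product of their bounds $b_j$ is at most $v$. Hence, for these forms,
$$\prod|L_j(\beta)|\lesssim v^{1-k/r}t^{-k\eta}\le t^{-\eta},\qquad|\beta|\lesssim t^3 .$$
For $k=1$ this is impossible by discreteness. For $k\ge2$, the subspace theorem contradicts the minimality of $k$. This proves the lower bound in (1), even for the quotient norm.

Minkowski's second theorem now bounds the last successive minimum of $\overline\Lambda$ by $O(v^{-1/r}t^{(r-1)\eta})$. The covering radius of $\Lambda_0$ in its real span is $O(1)$. Since $\eta$ is arbitrary, (2) follows. ∎

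By (14) and part 2 of Lemma 7.1 with $\kappa=\theta$,
$$\theta^2t^{-2}\asymp\varepsilon\lesssim\theta t^{-2}(t^d/\theta)^{1/r}t^\eta,\qquad\text{so}\qquad\theta^{r+1}\lesssim t^{d+r\eta}.$$
By (14) and part 1 with $\kappa=1$,
$$\theta\gtrsim t^{d/r-\eta}.$$
Since $t\to\infty$, these inequalities force $d/r\le(2r+1)\eta$, which is false for small $\eta$.

Both cases are impossible, so Theorem 1 is proved. Corollary 2 follows because $p_1=-2c_2$, Betti numbers are constant in families, and connected sum with $S^3\times S^3$ increases $b_3$ while preserving both forms. ∎
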